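\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=28mm]{geometry}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\title{Sphere packings as ground states of Swift--Hohenberg and Cahn--Hilliard--Swift--Hohenberg energies\\ with obstacle potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

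\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine which patterns are selected by Swift--Hohenberg energies when the order parameter is a volume fraction and hence nonnegative. In two and three dimensions, and in an open region of the phase diagram, the global minimizers are exactly the hard-sphere packings of one compactly supported radial spot. At the largest admissible concentration they are the densest packings: the triangular lattice in the plane and the close packings in space. Near the critical point, ground states at higher concentrations converge to densest packings. For the Cahn--Hilliard--Swift--Hohenberg system with obstacle potential we also obtain patterns with two scales, in which two macroscopic polymer phases are each filled with a densest packing of solvent droplets. The proofs rest on a calibration that depends on the Hessian. It also gives the sharp form of $\|\nabla\psi\|^2\le C\|\psi\|\|\Delta\psi\|$ for $\psi\geq0$, with $C=4/5$ in three dimensions.
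\end{abstract}

\section{Introduction}

The Swift--Hohenberg energy \cite{SH} and the phase field crystal energy \cite{EG} are standard models for spontaneous spatial order. Simulations produce stripes, spots and crystals. It is much harder to prove that one of these structures has less energy than all others, because the energy is invariant under rotations and the Euler--Lagrange equation has no maximum principle. In this work we solve this problem near the parameter value at which a pure phase loses its stability.

Our starting point is the model of Garcke, Lam, N\"urnberg and Signori \cite{GLNS}, which builds on \cite{Martinez}. It describes two polymers and a solvent in $\RR^d$, $d\in\{2,3\}$. The solvent has volume fraction $\psi$, and $\phi$ is the difference of the polymer fractions. With the obstacle potential, the pair $(\phi,\psi)$ takes values in the triangle
\[
\cK=\{(\phi,\psi)\in\RR^2:\ \psi\ge0,\ |\phi|\le1-\psi\},
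\]
the mean of $\phi$ is prescribed, and the free energy is
\begin{equation}\label{E}
\begin{aligned}
E(\phi,\psi)&=\int\frac\eps2|\nabla\phi|^2+\frac\lambda2|(\Delta+\omega^2)(\psi-\tfrac12)|^2+F_1(\phi,\psi)+\sigma\phi\Delta\psi\,dx,\\
F_1(\phi,\psi)&=-\frac\alpha2\phi^2-\frac g3(\psi-\tfrac12)^3-\frac\gamma2(\psi-\tfrac12)^2+\frac\delta2\phi^2(\psi-\tfrac12).
\end{aligned}
\end{equation}
Well-posedness of the associated gradient flow is proved in \cite{GLNS}. The simulations there show separated polymer phases carrying a fine structure, which for negative $g$ can consist of small islands. That paper does not address which patterns minimize $E$.

On an edge of $\cK$, and after rescaling, \eqref{E} reduces to the case $\ell=3$ of
\begin{equation}\label{F}
\cF_\Lambda(\psi)=\big\langle\,|(\Delta+1)\psi|^2-\Lambda\psi^2+\psi^\ell\,\big\rangle,\qquad\psi\ge0,
\end{equation}
where $\av{\cdot}$ is the spatial mean and $\av\psi$ is prescribed. For $\ell=4$ this is the vacancy phase field crystal energy of Chan, Goldenfeld and Dantzig \cite{CGD}, with their strong penalization of negative values replaced by a constraint. That model was designed on the premise that the peaks of $\psi$ behave like individual particles. Robbins, Archer, Thiele and Knobloch \cite{RATK} computed its phase diagram and found isolated peaks in the plane for small $\av\psi$ and $\Lambda\gtrsim0.4$.

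We prove that the particle picture is exact. Without the sign constraint, the state $\psi=0$ loses stability at $\Lambda=0$ and the critical modes are plane waves. With it, the threshold is $\Lambda_2=0.4637\ldots$ in the plane and $\Lambda_3=9/25$ in space, and the critical modes are radial functions with compact support. For $\Lambda$ slightly above $\Lambda_d$ and small mean, the ground states are precisely the arrangements of non-overlapping copies of a single spot. This regime ends at a concentration that is an explicit multiple of the optimal sphere packing density, and there the ground states are the densest packings. We then derive the corresponding phase diagram for \eqref{E}.

Let us compare this with earlier results. One-dimensional energies of this order have periodic minimizers \cite{LM}. In higher dimensions there are conditions for the global minimality of uniform states \cite{SCN,IZ}, and computer-assisted existence and stability proofs for particular patterns \cite{MCL}. For the sharp interface Ohta--Kawasaki energy, global minimality of lamellae was recently shown in \cite{Reggiani}. Crystallization theorems are known for models in which the particles are given in advance, see \cite{HR,Theil,BPT,FT,MS} and the review \cite{BL}. In \eqref{F}, the existence of particles, their shape and their hard-core interaction all have to be derived. We are not aware of an earlier result of this kind, nor of a proof of close packing for an energy of Swift--Hohenberg type.

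The main tool is a calibration. At each point we fit a translated multiple of the spot to the value and gradient of a competitor. We then show that, up to a divergence, the energy density controls the difference of the two Hessians. The divergence-free tensor $\Delta\psi\,I-D^2\psi$ that we use is classical \cite{Reilly}. Null Lagrangians were recently used to prove radial symmetry of magnetic skyrmions \cite{DMSS}, where the energy involves only first derivatives. A constant below one in the interpolation inequality is obtained for radial superharmonic functions in \cite{BG}. We describe limits of large systems by random translations, in the spirit of \cite{SS}.

Section~\ref{sec:main} fixes the setting and states the results, which are proved in Section~\ref{sec:analysis}. The calibration requires explicit inequalities for the critical profile, and these are verified in Section~\ref{sec:profile}.

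\section{Setting, main assumptions and results}\label{sec:main}

\subsection{Notation}
We put $n=d-1$. A periodic function is a function on a flat torus $\TT=\RR^d/\mathcal L$, identified with its extension to $\RR^d$. The lattice $\mathcal L$ is arbitrary and may vary from one function to the next. We write $\av f$ for the mean of $f$ over $\TT$, $\|\cdot\|$ for the $L^2$ norm, and identify radial functions with their profiles. We set
\[
e(\Lambda,m)=\inf\{\cF_\Lambda(\psi):\ \TT\text{ a flat torus},\ \psi\in H^2(\TT),\ \psi\ge0,\ \av\psi=m\}
\]
and call a function attaining this infimum a \emph{ground state}.

\begin{defn}[Local limits]
Let $\psi_j$ be functions on tori $\TT_j$ and let $\xi_j$ be uniformly distributed in $\TT_j$. A local limit of $(\psi_j)$ is a subsequential limit in law of $\psi_j(\cdot+\xi_j)$ in $W^{1,4}_{\rm loc}(\RR^d)$. For pairs $(\phi_j,\psi_j)$ we use the space $L^2_{\rm loc}\times W^{1,4}_{\rm loc}$.
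\end{defn}

A local limit is a stationary random field. It describes the pattern seen from a typical point.

\subsection{Packings and the critical profile}
An \emph{$R$-packing} is a set $X\subset\RR^d$ whose points have mutual distances at least $2R$. If $X$ is periodic, or random and stationary, its \emph{density} is the (expected) fraction of space covered by the balls $B_R(x)$, $x\in X$. We use two classical results.
\begin{itemize}
\item The density is at most $\Theta_2=\pi/\sqrt{12}$ in the plane \cite{Toth} and at most $\Theta_3=\pi/\sqrt{18}$ in space \cite{Hales}. These values are attained by the triangular lattice and by the face-centered cubic and hexagonal close packings. We call a packing of density $\Theta_d$ \emph{optimal}.
\item In the plane, each Voronoi cell of an $R$-packing has area at least $2\sqrt3R^2$, with equality only for the regular hexagon of inradius $R$ \cite{Toth}. Averaging over cells shows that an optimal planar packing is (almost surely) a triangular lattice of spacing $2R$.
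\end{itemize}

Let $j_1<j_2$ be the first two positive zeros of the Bessel function $J_{d/2-1}$, and set
\[
\Lambda_d=\Big(\frac{j_2^2-j_1^2}{j_2^2+j_1^2}\Big)^2,\qquad R_d^2=\frac{j_1^2+j_2^2}2 .
\]
The \emph{critical profile} is
\begin{equation}\label{U}
U(r)=c\,r^{1-d/2}\Big(\frac{J_{d/2-1}(j_1r/R_d)}{j_1J_{d/2}(j_1)}-\frac{J_{d/2-1}(j_2r/R_d)}{j_2J_{d/2}(j_2)}\Big),\qquad r\le R_d,
\end{equation}
extended by zero, with $c$ such that $U(0)=1$. It is the combination of the first two radial Dirichlet eigenfunctions of $B_{R_d}$ whose normal derivative vanishes. The two eigenvalues are $1\mp\sqrt{\Lambda_d}$. Hence $(\Delta+1)^2U=\Lambda_dU$ in $B_{R_d}$, and $U$ has a zero of order exactly three at $R_d$. We show in Section~\ref{sec:profile} that $U>0$ in $B_{R_d}$.

\subsection{Assumptions and main results}
We work under the following hypotheses, the second of which concerns only \eqref{E}.
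\begin{enumerate}[label=$(\mathrm{A\arabic*})$]
\item $d\in\{2,3\}$, and $\ell\ge3$ is an integer.
\item The constants $\lambda,\omega,\alpha_0>0$ and $g,\delta\in\RR$ are fixed, with $3\delta>2g$ and $|\delta|\le\alpha_0$. Moreover $\sigma=0$, $\alpha\ge\alpha_0$, $\gamma\in\RR$ and $0<\eps\le\lambda\omega^2$.
\end{enumerate}

\begin{thm}[Stability threshold of the pure phase]\label{thm:ineq}
Every nonnegative $\psi$ in $H^2(\TT)$ or $H^2(\RR^d)$ satisfies
\begin{equation}\label{sharp}
\|(\Delta+1)\psi\|^2\ge\Lambda_d\|\psi\|^2 .
\end{equation}
Equality holds if and only if $\psi=\sum_{x\in X}h_xU(\cdot-x)$ for an $R_d$-packing $X$ and heights $h_x>0$. Consequently,
\[
\|\nabla\psi\|^2\le\frac{2j_1j_2}{j_1^2+j_2^2}\,\|\psi\|\,\|\Delta\psi\| .
\]
This constant is sharp on $\RR^d$. It equals $0.7323\ldots$ for $d=2$ and $4/5$ for $d=3$.
\end{thm}

The next theorem is our main result.

\begin{thm}[Ground states are sphere packings]\label{thm:main}
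There is $\Lambda_*>\Lambda_d$, depending only on $d$ and $\ell$, with the following property. For each $\Lambda\in(\Lambda_d,\Lambda_*)$ there are $\mu,R>0$ and a radially decreasing $U_\Lambda\in C^2(\RR^d)$, positive in $B_R$ and zero outside, such that:
\begin{enumerate}[label=(\roman*)]
\item On every flat torus, every nonnegative $\psi\in H^2(\TT)$ satisfies $\cF_\Lambda(\psi)\ge-\mu\av\psi$. Equality holds if and only if
\begin{equation}\label{pack}
\psi=\psi_X:=\sum_{x\in X}U_\Lambda(\cdot-x)\qquad\text{for an $R$-packing }X .
\end{equation}
\item Let $m_*=\Theta_d|B_R|^{-1}\int U_\Lambda\,dx$. For $0<m\le m_*$ we have $e(\Lambda,m)=-\mu m$, and the ground states are exactly the functions $\psi_X$ with $X$ periodic of density $\Theta_dm/m_*$. For $m>m_*$ we have $e(\Lambda,m)>-\mu m$.
\item For $m=m_*$ and $d=2$ the ground state is unique up to rigid motions, and $X$ is a triangular lattice. For $m=m_*$ and $d=3$ the ground states are the periodic optimal packings, among them the face-centered cubic and hexagonal close packings.
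\end{enumerate}
\end{thm}

Next we describe the phase diagram around the point $(\Lambda,m)=(\Lambda_d,0)$, including concentrations above $m_*$. Put $I_k=\int U^k\,dx$ and $\varrho_d=\Theta_d/|B_{R_d}|$.

\begin{thm}[Crystallization near the critical point]\label{thm:crystal}
Let $b\in\RR$ and $\bar m>0$, and define
\[
H_*=\Big(\frac{b_+I_2}{(\ell-1)I_\ell}\Big)^{1/(\ell-2)},\qquad H=\max\Big\{H_*,\frac{\bar m}{\varrho_dI_1}\Big\},\qquad\varrho=\frac{\bar m}{HI_1}.
\]
With $\Lambda_s=\Lambda_d+bs^{\ell-2}$, we have
\[
\lim_{s\downarrow0}s^{-\ell}e(\Lambda_s,s\bar m)=\varrho\,(I_\ell H^\ell-bI_2H^2).
\]
Let $\psi_s\ge0$ be periodic with $\av{\psi_s}=s\bar m$ and $\cF_{\Lambda_s}(\psi_s)\le e(\Lambda_s,s\bar m)+o(s^\ell)$. Then $\psi_s/s$ has local limits as $s\downarrow 0$. Each of them has the form $H\sum_{x\in X}U(\cdot-x)$, where $X$ is a stationary $R_d$-packing of density $\varrho|B_{R_d}|$. In particular, $X$ is optimal whenever $\bar m\ge\varrho_dI_1H_*$.
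\end{thm}

For the coupled system we introduce
\[
k^2=\omega^2-\frac\eps{2\lambda},\qquad w=\frac{3\delta-2g}{3\lambda k^4},\qquad\Lambda=1-\frac{\lambda\omega^4-\alpha+g-\gamma-\frac52\delta}{\lambda k^4}.
\]
We use $(\Lambda,\alpha)$ in place of $(\gamma,\alpha)$ as independent parameters, and we measure lengths in units of $1/k$. Taking $\mu$, $m_*$ and $\psi_X$ from Theorem~\ref{thm:main} with $\ell=3$, we set
\[
m_c=\frac{m_*}w,\qquad\alpha_*=\lambda k^4\Big(1-\Lambda+\frac\mu w\Big)+\frac{\delta-g}2,\qquad\nu=\frac{\alpha_*-\alpha}{\lambda k^4}.
\]
Let $\cE(\phi,\psi)$ be the energy \eqref{E} per unit volume, minus its value at the pure phase $(1,0)$, multiplied by $2/(\lambda k^4)$. We minimize $\cE$ over all tori and all $\cK$-valued $(\phi,\psi)\in H^1\times H^2$ with $\av\phi=\bar\phi\in(-1,1)$.

\begin{thm}[Patterns of the coupled system]\label{thm:CHSH}
There are $\eps_0>0$ and $\Lambda_0>\Lambda_d$, depending only on $d,\lambda,\omega,g,\delta,\alpha_0$, such that the following holds for $\eps\le\eps_0$ and $\Lambda\in(\Lambda_d,\Lambda_0)$.
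\begin{enumerate}[label=(\roman*)]
\item If $\alpha>\alpha_*$, then $\inf\cE=0$, and $\av\psi\to0$ and $\av{|\phi|}\to1$ along every minimizing sequence.
\item If $\alpha<\alpha_*$ and $1-|\bar\phi|\le m_c$, then $\min\cE=-\nu(1-|\bar\phi|)$. The minimizers are exactly the pairs
\[
\psi=\psi_X/w,\qquad\phi=\operatorname{sign}(\bar\phi)\,(1-\psi),
\]
where $X$ is a periodic $R$-packing of density $\Theta_d(1-|\bar\phi|)/m_c$.
\item Suppose that $1-|\bar\phi|>m_c$ and $\alpha_*>\alpha_0$, and let $\alpha\uparrow\alpha_*$ with $\Lambda$ fixed. Then $\inf\cE=-\nu m_c+o(\nu)$. Configurations with $\cE\le\inf\cE+o(\nu)$ have local limits, and each of these has the form
\[
\psi=\psi_X/w,\qquad\phi=\pm(1-\psi),
\]
with $X$ an optimal stationary $R$-packing. The sign is constant in space, and it is positive with probability $\frac12\big(1+\bar\phi/(1-m_c)\big)$.
\end{enumerate}
\end{thm}

Part (iii) is a pattern with two scales. The polymers separate macroscopically according to the lever rule, and each polymer phase carries a densest packing of solvent droplets.

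\begin{remark}
By even reflection, the lower bounds and their equality cases also hold in rectangular boxes with Neumann boundary conditions, as used in the simulations of \cite{GLNS}.
\end{remark}

\begin{remark}
The constants $\Lambda_*$, $\Lambda_0$ and $\eps_0$ are not explicit. For the scalar energy, exact crystallization is proved on the curve $m=m_*(\Lambda)$, while above this curve the result is asymptotic. On the curve, the face-centered cubic and hexagonal close packings have exactly the same energy. We do not treat $\sigma\neq0$.
\end{remark}

\section{Mathematical analysis}\label{sec:analysis}

\subsection{The radial spot}
For a small parameter $\eta\ge0$ we consider
\[
L(v)=(\Delta v)^2-2|\nabla v|^2+W(v),\qquad W(s)=(1-\Lambda)s^2+\eta(as+s^\ell).
\]
We shall decrease the number $\eta_0>0$ finitely many times. Until Section~\ref{sec:coupled}, the positive constants $c,C$ in the estimates for the spot and the calibration depend only on $d$ and $\ell$.

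\begin{lem}\label{lem:spot}
There are numbers $\Lambda$, $a>0$, $R>0$ and a smooth radial function $u$ on $\overline{B_R}$, all depending smoothly on $\eta\in[0,\eta_0]$, such that
\begin{gather}
\Delta^2u+2\Delta u+\tfrac12W'(u)=0,\qquad u(0)=1,\qquad u(R)=u'(R)=u''(R)=0,\label{EL}\\
a\int_{B_R}u\,dx=(\ell-2)\int_{B_R}u^\ell\,dx.\label{balance}
\end{gather}
At $\eta=0$ we have $(\Lambda,R,u)=(\Lambda_d,R_d,U)$, and $d\Lambda/d\eta>0$ on $[0,\eta_0]$.
\end{lem}

\begin{proof}
Near the solution $U$, the regular radial solution of the differential equation with $u(0)=1$ and $\Delta u(0)=z$ depends smoothly on $(r^2,z,\Lambda,a,\eta)$. We regard the three conditions at $R$ together with \eqref{balance} as four equations for $(z,\Lambda,R,a)$. At $\eta=0$ they are solved by $U$, with $a=(\ell-2)I_\ell/I_1$.

Let $(\dot z,\dot\Lambda,\dot R,\dot a)$ lie in the kernel of the linearization. The corresponding variation $\dot u$ satisfies
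\[
((\Delta+1)^2-\Lambda_d)\dot u=\dot\Lambda U,\qquad\dot u(0)=\dot u(R_d)=\dot u'(R_d)=0,\qquad\dot u''(R_d)+U'''(R_d)\dot R=0 .
\]
Testing with $U$ gives $\dot\Lambda=0$. Thus $\dot u$ is a combination of the two eigenfunctions in \eqref{U}. It is a multiple of $U$ because $\dot u'(R_d)=0$, and it vanishes because $\dot u(0)=0$. Hence $\dot z=\dot R=0$, and \eqref{balance} gives $\dot a=0$. So the implicit function theorem applies. Differentiating \eqref{EL} at $\eta=0$ and testing with $U$ yields $I_2\,d\Lambda/d\eta=(\ell-1)I_\ell>0$.
\end{proof}

We extend $u$ by zero and write $Z=\Delta u$ and $L_u=Z^2-2u'^2+W(u)$. On $[0,R]$ we define
\begin{equation}\label{PY}
\begin{aligned}
P&=2Z'u'-Z^2+2u'^2+W(u),&Y&=-\int_0^rs^nP\,ds,\\
V&=2r^nZu'+\frac{r^{n+1}}nP+\frac Yn,&A_1&=\frac2{r^n}\int_0^rs^n\big(uW'(u)-2W(u)\big)\,ds .
\end{aligned}
\end{equation}
Here $uW'(u)-2W(u)=\eta((\ell-2)u^\ell-au)$, so that $A_1(R)=0$ by \eqref{balance}. Equation \eqref{EL} reads $Z''+\frac nrZ'+2Z+\frac12W'(u)=0$, and differentiation gives successively
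\begin{equation}\label{ident}
P'=-\frac{4n}ru'(Z'+u'),\qquad V'=r^nL_u,\qquad2V+\frac{r^n}2A_1=2r^n\big(Zu'-u(Z'+2u')\big).
\end{equation}
In the last identity, both sides vanish at $0$ and have derivative $r^n(2Z^2-4u'^2+uW'(u))$. Evaluating at $R$, where $P=0$, we find $V(R)=Y(R)=0$. In particular,
\begin{equation}\label{zero}
\int_{\RR^d}L(u)\,dx=0 .
\end{equation}
Finally, we set $\rho=R-r$ and
\begin{equation}\label{betachi}
p=-\frac{u'}u,\qquad\beta=\frac Y{nr^{n-1}u'^2},\qquad\chi=\beta+\frac{p\beta'}{2p'}=\frac{(p^2\beta)'}{(p^2)'} .
\end{equation}

Given a unit vector $e$ and a symmetric matrix $N$, let $S=e\cdot Ne$, $T=\tr N-S$ and $M=Ne-Se$. Let $N_0$ be the trace-free part of the block of $N$ on $e^\perp$, so that $N_0=0$ if $d=2$. We define the quadratic form
\[
Q(N)=S^2+2(1-\chi)ST+\Big(1-\frac{n-1}n\beta\Big)T^2+2\chi|M|^2+\beta|N_0|^2 .
\]

\begin{lem}\label{lem:bounds}
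The functions $\beta$ and $\chi$ are smooth in $r^2\in[0,R^2]$. Uniformly in $\eta\in[0,\eta_0]$ and $r\in(0,R)$, we have $Q(N)\ge c|N|^2$ and
\begin{equation}\label{bounds}
u\asymp\rho^3,\quad p\asymp\frac r\rho,\quad p'\asymp\frac1{\rho^2},\quad|Z|\le C\rho,\quad|A_1|\le C\eta r\rho^4,\quad|A_1'|\le C\eta\rho^3 .
\end{equation}
\end{lem}

\begin{proof}
Since $u$ has a triple zero at $R$, the function $u/(R^2-r^2)^3$ is smooth in $(r^2,\eta)$. At $\eta=0$ it is positive on $[0,R]$ by Lemma~\ref{lem:profile} below, so it stays positive for small $\eta$. Therefore $(R^2-r^2)p/r$ and $(R^2-r^2)^2p'$ are smooth as well. They equal $6$ and $12R^2$ at $r=R$. At $\eta=0$ they are positive on $[0,R)$ by the same lemma. This proves the first three estimates.

The bound for $Z$ follows from $Z(R)=0$. The bounds for $A_1$ hold because the integrand in its definition is $O(\eta s^n(R-s)^3)$ and has integral zero over $[0,R]$.

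By \eqref{ident} we have $P'=O(\rho^2)$, and $P(R)=Y(R)=0$. Hence $Y/(r^{n+1}(R^2-r^2)^4)$ is smooth in $(r^2,\eta)$, and so are $\beta$ and $\chi$. At $\eta=0$, Lemma~\ref{lem:profile} gives on $[0,R]$
\[
\chi>0,\qquad(1-\chi)^2<1-\frac{n-1}n\beta,\qquad\beta>0\ \text{ if }d=3 .
\]
These strict inequalities persist for small $\eta$, and they make $Q$ positive definite.
\end{proof}

\subsection{The calibration}
By \eqref{bounds}, the map $\nabla\log u:B_R\to\RR^d$ is a diffeomorphism with Lipschitz inverse. Thus, at each point where a function $v$ is positive, there are unique $h>0$ and $y\in B_R$ with
\[
v=h\,u(y),\qquad\nabla v=h\,\nabla u(y).
\]
These are smooth functions of $(v,\nabla v)$. We put
\[
r=|y|,\qquad e=\frac y{|y|},\qquad t=\frac{h-1}{h+1},\qquad N=D^2v-hD^2u(y).
\]
From now on, all radial functions are evaluated at $r$, and $S,T,M,N_0$ refer to this $e$ and this $N$.

\begin{prop}\label{prop:cal}
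For $\eta\in[0,\eta_0]$ and every nonnegative $v\in H^2(\TT)$,
\begin{equation}\label{coercive}
\int_\TT L(v)\,dx\ge c\int_{\{v>0\}}\cR\,dx,\qquad\cR:=|N|^2+\eta h^2\big(t^2u+(h-3)_+u^\ell\big).
\end{equation}
\end{prop}

\begin{proof}
Assume first that $v$ is smooth and positive. In Steps 1--3 we compute at points where $y\ne0$, and we abbreviate $\kappa=u'/r$.

\emph{Step 1: two divergences.} We have $D^2\log v=(D^2\log u)(y)+N/v$. Differentiating $\nabla\log v=(\nabla\log u)(y)$ therefore gives
\begin{equation}\label{Dy}
\nabla y=I+\frac1v(D^2\log u)^{-1}N,\qquad D^2\log u=-p'\,e\otimes e-\frac pr(I-e\otimes e).
\end{equation}
It follows that
\[
\nabla r=e-\frac{Ne}{p'v},\qquad\nabla h=-\frac{ph}{p'v}Ne,\qquad\dv e=\frac nr-\frac T{pv}.
\]
Hence, for any $C^1$ function $A(h,r)$,
\begin{equation}\label{div1}
\dv(Ae)=A_r+\frac nrA-\frac{A_r+phA_h}{p'hu}\,S+\frac A{hu'}\,T .
\end{equation}

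Next let $\mathbf b=\beta\,(\Delta v\,I-D^2v)\nabla v$. The matrix in brackets is divergence free. It maps $e$ to $(nh\kappa+T)e-M$, and $\nabla v=hu'e$. Thus
\begin{align*}
\dv\mathbf b&=\beta\big((\Delta v)^2-|D^2v|^2\big)+\beta'hu'(nh\kappa+T)+2(\chi-\beta)\big(S(nh\kappa+T)-|M|^2\big),\\
(\Delta v)^2-|D^2v|^2&=2(hu''+S)(nh\kappa+T)+\tfrac{n-1}n(nh\kappa+T)^2-2|M|^2-|N_0|^2 .
\end{align*}
Differentiating $Y=nr^{n-1}\beta u'^2$ gives $n\kappa\,(2\beta u''+(n-1)\beta\kappa+\beta'u')=-P$. Collecting terms, we arrive at
\begin{equation}\label{div2}
\dv\mathbf b=-h^2P+2n\chi h\kappa\,S+h\Big((n-1)\beta\kappa-\frac P{n\kappa}\Big)T+(S+T)^2-Q(N).
\end{equation}

\emph{Step 2: choice of $A$.} We take
\[
A=h^2(A_0+tA_1),\qquad A_0=\frac{V-Y}{r^n}=2Zu'+\frac rnP-(n-1)\beta\kappa u' .
\]
From \eqref{ident} we obtain
\begin{equation}\label{A0}
A_0'+\frac nrA_0=L_u+P,\qquad2A_0+\frac12A_1=2Zu'-2u(Z'+2u')-\frac{2Y}{r^n}.
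\end{equation}
We claim that
\begin{equation}\label{cancel}
2p'u(Z-n\chi\kappa)+A_0'+p\big(2A_0+\tfrac12A_1\big)=0 .
\end{equation}
Indeed, \eqref{betachi} and \eqref{A0} give
\begin{align*}
2p'uZ&=-2Z(pu'+u''),\\
-2np'u\chi\kappa&=\frac{nu^2}r(p^2\beta)'=-P+\Big(2p-\frac{n-1}r\Big)\frac Y{r^n},\\
A_0'&=L_u-2nZ\kappa+(n-1)\frac Y{r^{n+1}},\\
p\big(2A_0+\tfrac12A_1\big)&=2pZu'+2u'(Z'+2u')-\frac{2pY}{r^n}.
\end{align*}
The sum of these four lines is $L_u-P-2Z^2+2u'(Z'+2u')$, which is zero by the definition of $P$.

\emph{Step 3: the pointwise inequality.} We have
\[
L(v)=h^2(Z^2-2u'^2)+W(hu)+2hZ(S+T)+(S+T)^2 .
\]
Subtract \eqref{div1} and \eqref{div2}, and use \eqref{A0}, \eqref{cancel} and $h\,dt/dh=(1-t^2)/2$. The result is
\begin{equation}\label{master}
L(v)-\dv(Ae+\mathbf b)=Q(N)+\Sigma+\frac{ht}{p'u}\Big(A_1'+\big(2-\tfrac t2\big)pA_1\Big)S-\frac{htA_1}{u'}\,T,
\end{equation}
where
\begin{align*}
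\Sigma&=W(hu)-h^2W(u)-2h^2t\big(uW'(u)-2W(u)\big)\\
&=\eta h^2\Big(au\,\big(h^{-1}-1+2t\big)+u^\ell\big(h^{\ell-2}-1-2(\ell-2)t\big)\Big).
\end{align*}
Since $|t|<1$, we have $h^{-1}-1+2t=2t^2/(1+t)\ge t^2$ and $h-1-2t=2t^2/(1-t)\ge(h-3)_+$. Together with Bernoulli's inequality this gives
\[
\Sigma\ge\eta h^2\big(at^2u+(h-3)_+u^\ell\big).
\]
By \eqref{bounds}, the last two terms of \eqref{master} are bounded in absolute value by
\[
C\eta h|t|\rho^2|N|\le\tfrac12Q(N)+C\eta^2h^2t^2u .
\]
For small $\eta_0$ we conclude that
\begin{equation}\label{pointwise}
L(v)-\dv(Ae+\mathbf b)\ge c\,\cR .
\end{equation}

\emph{Step 4: integration.} The functions $A_0$ and $A_1$ are smooth and odd in $r$, and $\beta$ is smooth and even. So the field $Ae+\mathbf b$ is smooth, also where $y=0$. Both sides of \eqref{pointwise} are continuous functions of $(v,\nabla v,D^2v)$, and hence \eqref{pointwise} holds everywhere. Integrating it gives \eqref{coercive}.

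For general $v$, mollify and add a small positive constant. The approximations converge to $v$ in $H^2(\TT)$ and uniformly, so the left-hand side of \eqref{coercive} converges. Along a subsequence, their derivatives up to order two converge almost everywhere. Fatou's lemma on $\{v>0\}$ completes the proof.
\end{proof}

\subsection{Rigidity and compactness}

\begin{lem}\label{lem:rigid}
Let $v\ge0$ be continuous on $\RR^d$ and of class $H^2_{\rm loc}$ in $\{v>0\}$, with $N=0$ almost everywhere in this set. Then $v=\sum_{x\in X}h_xu(\cdot-x)$ for an $R$-packing $X$ and heights $h_x>0$.
\end{lem}

\begin{proof}
Let $O$ be a component of $\{v>0\}$. The map $y$ is a Lipschitz function of $\nabla\log v$, so it belongs to $H^1_{\rm loc}(O)$, and \eqref{Dy} gives $\nabla y=I$. Thus $y(x)=x-x_0$ in $O$ for some $x_0$. In particular $O\subset B_R(x_0)$, and $\nabla\log v=\nabla\log u(\cdot-x_0)$ in $O$. Hence $v$ is a constant multiple of $u(\cdot-x_0)$ in $O$. Since $v$ vanishes on $\partial O$, this boundary does not meet $B_R(x_0)$, and so $O=B_R(x_0)$. Distinct components are disjoint balls.
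\end{proof}

\begin{lem}\label{lem:compact}
Fix $\eta\in[0,\eta_0]$. Let $v_j\ge0$ be periodic $H^2$ functions such that $\av{|\Delta v_j|^2+v_j^\ell}$ is bounded and $\av{L(v_j)}\to0$. Then $(v_j)$ has local limits, and each of them has the form $v=\sum_{x\in X}h_xu(\cdot-x)$ with a stationary $R$-packing $X$. If $\eta>0$, all heights $h_x$ equal one.

Let $\Pi(I)$ be the expected number of points of $X$ per unit volume with $h_x\in I$. Then $\Pi$ has total mass at most $\Theta_d/|B_R|$. Along the subsequence that defines $v$,
\begin{equation}\label{moments}
\lim_j\av{v_j^i}=\int u^i\,dx\int h^i\,d\Pi\quad(i=1,2),\qquad\liminf_j\av{v_j^\ell}\ge\int u^\ell\,dx\int h^\ell\,d\Pi .
\end{equation}
\end{lem}

\begin{proof}
Denote the random translates again by $v_j$. As $\av{|D^2v_j|^2}=\av{|\Delta v_j|^2}$, the expectation $\EE\|v_j\|^2_{H^2(B)}$ is bounded for each ball $B$. The embedding $H^2(B)\subset W^{1,4}(B)$ is compact for $d\le3$, so the laws are tight. By Skorokhod's theorem we may assume that $v_j\to v$ almost surely in $W^{1,4}_{\rm loc}$, hence locally uniformly. By \eqref{coercive}, after passing to a further subsequence, we may also assume that almost surely $\int_{B\cap\{v_j>0\}}\cR_j\,dx\to0$ for every ball $B$.

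The matrix $hD^2u(y)$ equals $v\,\mathcal M(\nabla v/v)$, where $\mathcal M$ is continuous and $|\mathcal M(\xi)|\le C(1+|\xi|^2)$ by \eqref{bounds}. On compact subsets of $\{v>0\}$ we thus have
\[
D^2v_j=N_j+v_j\mathcal M(\nabla v_j/v_j)\to v\,\mathcal M(\nabla v/v)\quad\text{in }L^2 .
\]
So Lemma~\ref{lem:rigid} applies to $v$. If $\eta>0$, Fatou's lemma gives $t=0$, that is, $h_x=1$.

The balls $B_R(x)$ are disjoint, so stationarity yields $\EE\,v(0)^i=\int u^i\,dx\int h^i\,d\Pi$ for every $i$. Also $\av{v_j^i}=\EE\,v_j(0)^i$. For $i\le2<\ell$ these variables are uniformly integrable, and for $i=\ell$ we use Fatou's lemma. Finally, $|B_R|$ times the mass of $\Pi$ is the density of $X$.
\end{proof}

\subsection{Ground states of the scalar energy}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
For $\eta=0$ we have $\int L(\psi)\,dx=\|(\Delta+1)\psi\|^2-\Lambda_d\|\psi\|^2$. On a torus, the inequality and the necessity of the equality condition follow from Proposition~\ref{prop:cal} and Lemma~\ref{lem:rigid}. Sufficiency follows from \eqref{zero} and homogeneity.

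On $\RR^d$, multiply $\psi$ by cutoff functions that equal one on larger and larger balls, and regard the products as functions on large tori. Passing to the limit shows that \eqref{coercive} holds on $\RR^d$, and we conclude in the same way.

By dilation, $s^2\|\Delta\psi\|^2-2s\|\nabla\psi\|^2+(1-\Lambda_d)\|\psi\|^2\ge0$ for all $s>0$. Minimizing in $s$ gives the last inequality of the theorem, with equality for $\psi=U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:spot}, $\eta\mapsto\Lambda$ maps $(0,\eta_0)$ bijectively onto an interval $(\Lambda_d,\Lambda_*)$. Put $s=\eta^{1/(\ell-2)}$, $U_\Lambda=su$ and $\mu=s\eta a$. Then
\begin{equation}\label{scale}
\cF_\Lambda(sv)+\mu\av{sv}=s^2\av{L(v)} .
\end{equation}
The right-hand side is nonnegative by Proposition~\ref{prop:cal}. If it vanishes, then $N=0$ and $h=1$ almost everywhere in $\{v>0\}$, and Lemma~\ref{lem:rigid} gives \eqref{pack}. The converse follows from \eqref{zero}. This proves (i).

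A packing of density $\theta$ has $\av{\psi_X}=m_*\theta/\Theta_d$. Every $\theta\in(0,\Theta_d]$ is attained by dilating an optimal lattice. This proves the statements in (ii) for $m\le m_*$.

Conversely, suppose that $e(\Lambda,m)=-\mu m$, and let $sv_j$ be a minimizing sequence. By \eqref{scale}, $\av{L(v_j)}\to0$. The energy bound and Young's inequality show that $\av{|\Delta v_j|^2+v_j^\ell}$ is bounded. By \eqref{moments}, $m\le m_*$. Part (iii) follows from (ii) and the results on packings quoted in Section~\ref{sec:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
We use $L$ with $\eta=0$ and put $q(h)=I_\ell h^\ell-bI_2h^2$. For $\psi=sv$,
\begin{equation}\label{split}
s^{-\ell}\cF_{\Lambda_s}(\psi)=s^{2-\ell}\av{L(v)}+\av{v^\ell-bv^2}.
\end{equation}
Since $\varrho\le\varrho_d$, there is a lattice $R_d$-packing with $\varrho$ points per unit volume. Placing a copy of $HU$ at each of its points shows that $s^{-\ell}e(\Lambda_s,s\bar m)\le\varrho\,q(H)$.

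Now let $v_s=\psi_s/s$. By \eqref{split}, Theorem~\ref{thm:ineq} and Young's inequality, $\av{v_s^\ell}$ is bounded and $\av{L(v_s)}=O(s^{\ell-2})$. Hence $\av{|\Delta v_s|^2}$ is bounded too, and Lemma~\ref{lem:compact} applies. Along the subsequence defining any local limit,
\[
\liminf s^{-\ell}\cF_{\Lambda_s}(\psi_s)\ge\int q\,d\Pi,\qquad\int h\,d\Pi=\varrho H,\qquad\int d\Pi\le\varrho_d .
\]
Let
\[
\mathsf p=Hq'(H)-q(H)=H^2\big((\ell-1)I_\ell H^{\ell-2}-bI_2\big).
\]
Then $\mathsf p\ge0$. If $\mathsf p>0$, then $H>H_*$ and hence $\varrho=\varrho_d$.

The function $q(h)-q'(H)h+\mathsf p$ is nonnegative at $0$ and has a double zero at $H$. Its second derivative is strictly increasing and is positive at $H$. It is therefore positive for all $h>0$ with $h\ne H$. We obtain
\[
\int q\,d\Pi\ge q'(H)\varrho H-\mathsf p\int d\Pi\ge q'(H)\varrho H-\mathsf p\varrho=\varrho\,q(H).
\]
This matches the upper bound, so equality holds throughout. Thus $\Pi$ is concentrated at $H$, and the constraint on its first moment shows that its mass is $\varrho$.
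\end{proof}

\subsection{The coupled system}\label{sec:coupled}
In this subsection $\ell=3$. The gradient term of $\phi$ produces an indefinite coupling with $\Delta\psi$, which we control with the following estimate.

\begin{lem}\label{lem:lap}
There are $C_0,C>0$, depending only on $d$, such that for $0<\eta\le\min\{\eta_0,1/6\}$ and all nonnegative $v\in H^2(\TT)$,
\[
\int_\TT\big(|\Delta v|-C_0/\eta\big)_+^2\,dx\le C\int_\TT L(v)\,dx .
\]
\end{lem}

\begin{proof}
By approximation we may assume that $v$ is smooth and positive. Put $K=1/\eta$. Choose $C_1$ such that $G=(R^2-r^2)^2-C_1u^3$ has mean zero over $B_R$, and let $F=r^{-n}\int_0^rs^nG\,ds$. Then $F$ is smooth and odd, with $|F|\le Cr\rho^3$ and $|F'|\le C\rho^2$.

We apply \eqref{div1} to $A=(h-K)_+^2F$. By \eqref{bounds},
\[
\big|\dv(Ae)-(h-K)_+^2G\big|\le C(h-K)_+\rho\,|N| .
\]
Integrating and using Young's inequality, we get
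\[
\int_\TT(h-K)_+^2\rho^2\,dx\le C\int_\TT|N|^2+(h-K)_+^2u^3\,dx\le C\int_\TT\cR\,dx .
\]
In the last step we used that $\eta(h-3)\ge1/2$ wherever $h>K$. Finally,
\[
|\Delta v|\le\sqrt d\,|N|+h|Z|\le\sqrt d\,|N|+C(h-K)_+\rho+C_0K,
\]
and Proposition~\ref{prop:cal} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CHSH}]
Constants may now depend on the quantities fixed in (A2). Since $\omega^2/2\le k^2\le\omega^2$, the number $w$ is bounded above and below. We choose $\Lambda_0$ such that $\eta\le\min\{\eta_0,1/6,w/12\}$. Then $0\le\psi_X/w\le1/12$, so the configurations in the theorem take values in $\cK$.

\emph{Step 1: a lower bound.} Let
\[
\zeta=1-\psi-|\phi|\in[0,1],\qquad\vartheta=\frac{\eps}{\lambda k^2},\qquad v=\frac{w\psi}{\eta},\qquad\cD=\frac{\eta^2}{w^2}\av{L(v)}\ge0 .
\]
The definitions of $w$, $\Lambda$ and $\nu$ say that, up to an additive constant,
\[
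\frac2{\lambda k^4}\Big(\frac{\lambda\omega^4}2(\psi-\tfrac12)^2+F_1(1-\psi,\psi)\Big)=\Big(\frac\mu w-\nu\Big)\psi+(1-\Lambda)\psi^2+w\psi^3 .
\]
In the rescaled variables, the derivative terms of $\cE$ are $\av{\vartheta|\nabla\phi|^2+(\Delta\psi)^2-(2+\vartheta)|\nabla\psi|^2}$. Moreover $|\nabla\phi|=|\nabla(\psi+\zeta)|$ almost everywhere. Hence
\begin{equation}\label{Eid}
\cE=\cD-\nu\av\psi+\Big\langle\vartheta|\nabla\zeta|^2-2\vartheta\zeta\Delta\psi+\frac{\alpha-\delta(\psi-\frac12)}{\lambda k^4}\,\zeta\,(1-\psi+|\phi|)\Big\rangle .
\end{equation}
By (A2), the last term is at least $c\,\zeta(1-\psi)$.

Where $\psi>1/2$ we have $h\ge v\ge6$, and so $(\eta/w)^2\cR\ge w\psi^3/2\ge w/16$. By \eqref{coercive}, the volume fraction of this set is at most $C\cD$. Thus
\[
\av\zeta\le C\big(\av{\zeta(1-\psi)}+\cD\big).
\]
Next, Lemma~\ref{lem:lap} and $\zeta^2\le\zeta$ give
\[
2\av{\zeta|\Delta\psi|}\le C\av\zeta+\big\langle(|\Delta\psi|-C_0/w)_+^2\big\rangle\le C\big(\av\zeta+\cD\big).
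\]
We insert these bounds into \eqref{Eid}. If $\eps_0$ is small enough, then
\begin{equation}\label{key}
\cE\ge\tfrac12\cD+c\av\zeta-\nu\av\psi .
\end{equation}
Conversely, \eqref{Eid} shows that $\cE=-\nu\av\psi$ if $\psi=\psi_X/w$ and $\phi=\pm(1-\psi)$.

\emph{Step 2: mixing the two signs.} Take either $\psi=0$, or $\psi=\psi_X/w$ with $X$ an optimal lattice, and suppose that $|\bar\phi|<1-\av\psi$. On a torus with one very long period, let $\phi=(1-\psi)\Xi$. Here $\Xi$ equals $1$ and $-1$ on two slabs and is affine in two transition layers of unit width. By continuity we can choose the widths of the slabs so that $\av\phi=\bar\phi$. The contribution of the layers to $\cE$ vanishes as the period tends to infinity. Therefore $\inf\cE\le0$, and $\inf\cE\le-\nu m_c$ if $1-|\bar\phi|>m_c$.

\emph{Step 3: conclusion.} If $\nu<0$, then (i) follows from \eqref{key} and Step 2.

If $\nu>0$, we use $\av\psi\le1-\av{|\phi|}\le1-|\bar\phi|$. By \eqref{key}, $\cE\ge-\nu(1-|\bar\phi|)$. Equality holds exactly when $\cD=0$, $\zeta=0$ and $\phi$ does not change sign. Theorem~\ref{thm:main} now gives (ii).

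In the situation of (iii), Step 2 and \eqref{key} yield
\[
0\le\tfrac12\cD+c\av\zeta\le\nu\big(\av\psi-m_c+o(1)\big).
\]
Thus $\cD\to0$, $\av\zeta\to0$ and $\liminf\av\psi\ge m_c$. Since $F_1$ stays bounded on $\cK$, the energy also bounds $\av{|\nabla\phi|^2+|\Delta\psi|^2}$. So local limits exist, and by Lemma~\ref{lem:compact} they satisfy $\psi=\psi_X/w$. Moreover, \eqref{moments} forces $X$ to be optimal and $\av\psi\to m_c$. Together with \eqref{key}, this proves $\inf\cE=-\nu m_c+o(\nu)$.

In the limit, $\phi\in H^1_{\rm loc}$ and $|\phi|=1-\psi\ge11/12$. Hence $\phi/(1-\psi)$ is an $H^1_{\rm loc}$ function with values $\pm1$, so it is constant in space. Conditioned on either sign, $X$ is still stationary and has density at most $\Theta_d$. It is therefore optimal for each sign. The probabilities of the two signs now follow from $\EE\,\phi(0)=\bar\phi$.
\end{proof}

\section{Estimates for the critical profile}\label{sec:profile}

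It remains to prove the following lemma. Its proof uses only \eqref{U}, the definitions \eqref{PY} and \eqref{betachi}, and the identities $P(R)=Y(R)=0$.

\begin{lem}\label{lem:profile}
Let $\eta=0$. Then $U/(R_d^2-r^2)^3>0$ on $[0,R_d]$, and $p'>0$ on $[0,R_d)$. Moreover, on $[0,R_d]$,
\[
0<\chi<2\quad\text{if }d=2,\qquad\qquad\tfrac38\le\beta,\chi\le\tfrac23\quad\text{if }d=3 .
\]
\end{lem}

The assertions are invariant under dilations and under multiplication of $U$ by a positive constant. After such a change we have $U=\varphi_1-\varphi_2$ with $-\Delta\varphi_i=\lambda_i\varphi_i$, and the definition of $P$ becomes
\begin{equation}\label{Pphi}
\begin{aligned}
P&=2Z'U'-Z^2+(\lambda_1+\lambda_2)U'^2+\lambda_1\lambda_2U^2\\
&=(\lambda_2-\lambda_1)\big(\varphi_1'^2+\lambda_1\varphi_1^2-\varphi_2'^2-\lambda_2\varphi_2^2\big).
\end{aligned}
\end{equation}

\subsection{Three dimensions}
We take the radius to be $\pi$. Then $\lambda_1=1$, $\lambda_2=4$, and
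\[
\varphi_1=\frac{\sin r}r,\qquad\varphi_2=-\frac{\sin2r}{2r},\qquad U=\frac{\sin r\,(1+\cos r)}r .
\]
For $f_i=r\varphi_i$ we have $r^2(\varphi_i'^2+\lambda_i\varphi_i^2)=1-(f_i^2/r)'$. Hence \eqref{Pphi} gives
\[
Y=\frac{3(f_1^2-f_2^2)}r=\frac{3\sin^4r}r .
\]
With $\tau=\tan(r/2)$ and $z=\frac1r-\frac12\cot\frac r2$, we find
\[
p^2\beta=\frac Y{2rU^2}=\frac32\tau^2,\qquad p=\frac32\tau+z .
\]
We compare the partial fraction expansions
\[
z=\sum_{m\ge1}\frac{2r}{(2m)^2\pi^2-r^2},\qquad\tau=\sum_{m\ge1}\frac{4r}{(2m-1)^2\pi^2-r^2}
\]
term by term. This shows that $0\le z\le\tau/2$ and $0\le z'\le\tau'/2$ on $[0,\pi)$. So $p/\tau$ and $p'/\tau'$ lie in $[\frac32,2]$. Therefore $\beta=\frac32\tau^2/p^2$ and $\chi=\frac32\tau\tau'/(pp')$ lie in $[\frac38,\frac23]$. \qed

\subsection{Two dimensions}
We take the radius to be $1$, so that $\lambda_i=j_i^2$. We put $D=\lambda_2-\lambda_1$ and $\tau=1-r^2$, and a dot now denotes $d/d\tau$. We need the tabulated values \cite{Watson}
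\[
j_1=2.40483,\qquad j_2=5.52008,\qquad J_1(j_1)=0.51915,\qquad J_1(j_2)=-0.34026,
\]
rounded to five decimals. We also use that for $m\ge3$ the first positive zero of $J_m$ exceeds $6$.

\emph{Step 1: power series.} Let $\varphi_i=2J_0(j_ir)/(j_iJ_1(j_i))$. Lommel's expansion \cite[\S5.22]{Watson} gives
\[
\dot\varphi_i=\frac{J_1(j_ir)}{rJ_1(j_i)}=\sum_{m\ge0}\frac{(j_i/2)^m}{m!}\,\frac{J_{m+1}(j_i)}{J_1(j_i)}\,\tau^m .
\]
By the recurrence for Bessel functions, the coefficients $a_m$ of either series satisfy
\begin{equation}\label{rec}
a_0=a_1=1,\qquad a_m=a_{m-1}-\frac{\lambda_i}{4m(m-1)}\,a_{m-2}.
\end{equation}
Thus
\[
\dot\varphi_1=1+\tau+\sum_{m\ge2}b_m\tau^m,\qquad\dot\varphi_2=1+\tau-\sum_{m\ge2}c_m\tau^m,\qquad b_m,c_m>0 .
\]
With $s_m=b_m+c_m$ we have $s_2=D/8$, $s_3=D/6$ and, to three decimals,
\[
\begin{array}{c|cccc}
m&2&3&4&5\\\hline
b_m&0.277&0.036&0.003&0.000\\
c_m&2.809&4.079&2.295&0.742\\
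s_m&3.086&4.115&2.298&0.742
\end{array}
\]
We have $b_m<c_m$ for all $m\ge2$. For $m\ge5$ this holds because $J_{m+1}$ is increasing on $[0,m+1]$ and $|J_1(j_2)|<J_1(j_1)$.

By \eqref{rec}, for $m\ge2$ the positive ratios $x_m=a_{m+1}/a_m$ satisfy
\[
x_m(1-x_{m+1})=\frac{\lambda_i}{4(m+1)(m+2)} .
\]
Hence $x_m<1$ for $m\ge3$, and $s_m$ is decreasing for $m\geq3$. The series representation shows that $x_m=O(m^{-2})$. Since $\lambda_2m\le4(m+1)(m+2)$ for $m\ge5$, downward induction gives $x_m\le1/(m-1)$ for all $m\ge5$.

\emph{Step 2: the function $p$.} We write $U=\frac D{24}\tau^3G$, where
\[
G=\sum_{m\ge0}G_m\tau^m,\qquad G_m=\frac{24\,s_{m+2}}{D(m+3)}>0,\qquad G_0=G_1=1,\qquad0.4<G_2<0.5 .
\]
We have $(m+1)G_{m+1}\le G_m$ for all $m$. This follows from the table for $m\le2$, and from the bound on $x_{m+2}$ for $m\ge3$. So $0\le\ddot G\le\dot G\le G$ on $[0,1]$.

For $q=\dot U/U=3/\tau+\dot G/G$ we deduce that $q\ge3/\tau$ and $\dot q\le-3/\tau^2+1\le-2/\tau^2$. Since $p=2rq$, it follows that
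\begin{equation}\label{den}
-\tau^3\frac d{d\tau}p^2=\tau^3\big(4q^2-8(1-\tau)q\dot q\big)\ge36\tau+48(1-\tau)\ge36 .
\end{equation}
In particular $p'=-(2q)^{-1}\,d(p^2)/d\tau$ is positive for $0\le r<1$.

\emph{Step 3: the function $Y$.} By \eqref{Pphi} we have $\dot Y=P/2$ and $\ddot Y=2D(\dot\varphi_1^2-\dot\varphi_2^2)$. Furthermore, $Y=\dot Y=0$ at $\tau=0$. The coefficient of $\tau^m$ in $\dot\varphi_1^2-\dot\varphi_2^2$ is
\[
C_m=2s_m+2s_{m-1}-\sum_{i=2}^{m-2}(c_i-b_i)s_{m-i},\qquad s_1:=0 .
\]
Thus $C_2=D/4$, $C_3=7D/12$ and $C_4=5.01\ldots$\,. For $m\ge5$ we have $s_m\le s_{m-2}$ and $s_{m-1}\le s_{m-3}$, so that
\[
C_m\le2s_m+2s_{m-1}-2.5\,s_{m-2}-4s_{m-3}<0 .
\]
Integrating twice, we obtain
\[
\tilde Y:=\frac{576\,Y}{D^2\tau^6}=\frac{24}{\tau^2}+\frac{33.6}\tau+y_0-\sum_{m\ge1}y_m\tau^m,\qquad0<y_0<8,\qquad y_m>0 .
\]
This function is decreasing and vanishes at $\tau=1$, that is, at $r=0$. Hence it is nonnegative. Evaluating \eqref{Pphi} at $r=0$ gives
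\[
81.6+\sum_{m\ge1}my_m=-\frac{d\tilde Y}{d\tau}(1)=\frac{1152}D\Big(\frac1{J_1(j_2)^2}-\frac1{J_1(j_1)^2}\Big)<231 .
\]
Therefore $\sum_{m\geq1} my_m<150$.

\emph{Step 4: conclusion.} We have $p^2\beta=Y/U^2=\tilde Y/G^2$. By Steps 2 and 3,
\[
48\le-\tau^3G^2\frac d{d\tau}(p^2\beta)=-\tau^3\frac{d\tilde Y}{d\tau}+2\tau^3\tilde Y\,\frac{\dot G}G\le48+82\tau+68\tau^2+166\tau^3 .
\]
On the other hand,
\[
72G^2\ge72(1+\tau+0.4\tau^2)^2\ge72+144\tau+129\tau^2+57\tau^3 ,
\]
and this is strictly larger than $48+82\tau+68\tau^2+166\tau^3$ on $[0,1]$. Hence
\[
0<-\tau^3\frac d{d\tau}(p^2\beta)<72\qquad\text{on }[0,1].
\]
The left-hand side of \eqref{den} is continuous on $[0,1]$ and at least $36$. Dividing the two expressions gives $0<\chi<2$ on the closed interval, which completes the proof of Lemma~\ref{lem:profile}. \qed

\end{document}
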